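\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mG}{{\mathbb G}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mV}{{\mathbb V}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\oO}{{\overline{O}}}
\newcommand{\oU}{{\overline{U}}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\relint}{\operatorname{relint}}
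\newcommand{\Spec}{\operatorname{Spec}}

\title{Positivity in the Grothendieck group of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the classes of all direct images of canonical sheaves in
the Grothendieck group of a complex spherical variety. They are exactly
the nonnegative integer combinations of finitely many explicit classes:
the canonical sheaves of Borel orbit closures, twisted by roots of
invertible functions. This extends Brion's sign rule for flag
varieties, and the twists cannot be omitted. The proof rests on a
degeneration theorem valid for every action of a connected solvable
group. As an application, Kronecker, plethysm and branching
multiplicities are nonnegatively weighted counts of rational points in
polytopes that depend linearly on a shift of the highest weight.
\end{abstract}

\maketitle

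\section*{Introduction}

Let $X$ be a complex variety on which a connected solvable group $B$
acts with finitely many orbits (conventions are collected below). The
main examples are the spherical varieties, with $B$ a Borel subgroup.
They include flag varieties, toric varieties, complete quadrics and
the wonderful compactifications of adjoint groups. By a theorem of
A.~Hirschowitz \cite{Hi}, see also \cite{FMSS}, every subvariety $Y$
satisfies
$$
[Y]=\sum_O\,a_O\,[\oO]
$$
in the Chow group of $X$, where $O$ runs over the orbits and the $a_O$
are nonnegative integers.

\smallskip

For flag varieties, M.~Brion \cite{Br} lifted this statement to the
Grothendieck group $G_0(X)$ of coherent sheaves. If $Y$ has rational
singularities, then $[\omega_Y]$ is a nonnegative combination of the
classes of the canonical sheaves of Schubert varieties. This proved a
conjecture of A.~S.~Buch \cite{Bu} on the signs of $K$-theoretic
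structure constants. Such positivity results are now known in
equivariant $K$-theory \cite{AGM}, for Kac--Moody groups \cite{Ku,BK}
and in quantum $K$-theory \cite{BCMP}. These works extract each
coefficient by intersecting with a dual Schubert class in general
position, and then apply a vanishing theorem. That method is not
available on a general spherical variety, where orbit closures cannot
be put in general position and their classes are not independent.

\smallskip

In fact the literal extension of Brion's theorem is false, already for
toric varieties (see the Example in Section 3). The correct statement
involves further sheaves. For an orbit $O$, let
$\Lambda_O=\cO(O)^*/\mC^*$, a free abelian group of finite rank.
Represent $\theta\in\Lambda_O\otimes\mQ/\mZ$ by a root $u^{1/m}$ of an
invertible function on $O$. Choose a desingularization
$\pi:Z\to\oO$ which is an isomorphism over $O$, such that $Z-O$ is a
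divisor with simple normal crossings. We set
$$
D_\theta=\lceil\tfrac1m\dv_Z(u)\rceil
\quad\text{and}\quad
\omega_{O,\theta}=\pi_*\,\omega_Z(D_\theta).
$$
If $\oO$ has rational singularities, then $\omega_{O,0}=\omega_{\oO}$.

\begin{theorem}\label{main}
Let $B$ act on $X$ with finitely many orbits. Then the sheaves
$\omega_{O,\theta}$ fall into finitely many isomorphism classes, and
the following conditions on $\xi\in G_0(X)$ are equivalent.

\noindent
(i) $\xi=[R^if_*\omega_Y]$ for some variety $Y$ with rational
singularities, some proper morphism $f:Y\to X$ and some $i\geq0$.

\noindent
(ii) $\xi=\sum_{O,\theta}\,n_{O,\theta}\,[\omega_{O,\theta}]$ for some
nonnegative integers $n_{O,\theta}$, almost all zero.
\end{theorem}

We denote by $G_+(X)$ the finitely generated monoid formed by these
classes. By duality, Theorem \ref{main} gives an expansion with
alternating signs for the structure sheaf of any subvariety with
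rational singularities (Corollary \ref{signs}). When the orbits are
affine spaces there are no twists, and for flag varieties one recovers
\cite{Br} Theorem 1. Our concern is the general case, where the orbits
have torus factors.

\smallskip

The origin of the twists is visible when $X$ is the projective toric
variety of a lattice polytope $P$, and $Y$ is the normalized closure
of a subtorus. Then $Y$ is the toric variety of a projection $Q$ of
$P$. The adjoint sections on $Y$ correspond to the interior lattice
points of $Q$. A general linear function on $P$ subdivides $Q$ into
cells, each of which is the bijective image of a face of $P$. Thus the
interior lattice points of $Q$ are distributed among the relative
interiors of certain faces of $P$. However, the lattice of a face has
only finite index in the lattice of its image. Each coset contributes
one term $\omega_{O,\theta}$.

\smallskip

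For general $Y$, we move the sheaf $R^if_*\omega_Y$ by one-parameter
subgroups of $B$ and pass to the limit. An arbitrary flat limit retains
no positivity. We use the limit provided by M.~Saito's theory of Hodge
modules, which is filtered by sheaves of the same kind as the initial
one. The process can then be iterated, and each step gains invariance
under one more subgroup. The resulting degeneration
(Theorem \ref{degeneration}) exists for {\it every} $B$-variety.
Two earlier ideas enter here. Nearby cycles along a one-parameter
subgroup were used to produce invariant sheaves on flag varieties by
Emerton, Nadler and Vilonen \cite{ENV}. The filtration on our limit
generalizes the filtration by multiplier ideals, as described by Budur
and Saito \cite{BS}.

\smallskip

For projective $X$, we deduce an analogue of the positivity of
structure constants: the cone dual to $G_+(X)$ is closed under
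products. We also show that vanishing theorems of Kodaira type for
equivariant vector bundles can be tested on the finitely many sheaves
$\omega_{O,\theta}$ (Theorem \ref{products}). For $X$ an affine space,
we obtain a positive formula for the multigraded Hilbert series of the
canonical module of a rational singularity (Theorem \ref{series}). It
has the shape familiar from triangulations of lattice polytopes; see
\cite{BM}, and \cite{KSt} for the relation of those to limit Hodge
structures. It yields polyhedral formulae for multiplicities in
representation theory (Corollary \ref{mult}).

\smallskip

We do not obtain a counting rule for the integers $n_{O,\theta}$, which
in general are not unique. In particular, the counting rule of Hodges
and Yin \cite{HY} for the cohomology of flag varieties of type $A$ is
not extended here to $K$-theory. Our arguments are also confined to
characteristic zero.

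\smallskip

Section 1 establishes the basic properties of the sheaves
$\omega_{O,\theta}$ and states the results of Hodge theory that we use.
Section 2 constructs the degeneration and proves Theorem \ref{main}.
Section 3 treats products, vanishing and toric varieties, and Section 4
treats Hilbert series and multiplicities.

\medskip

\noindent
{\bf Notation and conventions.} A {\it variety} is a reduced
quasi-projective scheme over $\mC$. It may be empty or disconnected,
and its components may have different dimensions. A variety $Y$ has
{\it rational singularities} if it is normal and
$R^i\varphi_*\cO_{\tilde Y}=0$ for $i\geq1$, where
$\varphi:\tilde Y\to Y$ is a desingularization. Then $Y$ is
Cohen--Macaulay and $R\varphi_*\omega_{\tilde Y}=\omega_Y$, the sheaf
of top degree forms that are regular on the nonsingular locus. So $Y$
may be assumed nonsingular in Theorem \ref{main} (i).

We use two vanishing theorems for a proper morphism $f:Y\to X$ with
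$Y$ nonsingular. If each component of $Y$ is generically finite over
its image, then $R^if_*\omega_Y=0$ for $i\geq1$
(Grauert--Riemenschneider); we then say that $f$ is {\it generically
finite}. If $X$ is projective and $\cL$ is ample, then
$H^q(X,\cL\otimes R^if_*\omega_Y)=0$ for $q\geq1$ and all $i$
(\cite{Ko} Theorem 2.1).

The Grothendieck ring of vector bundles is $K^0(X)$; it acts on
$G_0(X)$. The letter $B$ denotes a connected solvable linear algebraic
group. Every $B$-orbit is isomorphic as a variety to
$\mG_m^a\times\mA^b$ for some $a$, $b$, see \cite{Ro}.

\section{Preliminaries on canonical sheaves}

We begin with the elementary part of Theorem \ref{main}.

\begin{lemma}\label{twisted}
Let $O$ be an orbit in a $B$-variety $X$.

\noindent
(i) Up to isomorphism, $\omega_{O,\theta}$ depends only on $O$ and
$\theta$. It is a direct summand of the direct image of the canonical
sheaf of a nonsingular variety under a proper, generically finite
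morphism. Moreover, $R^i\pi_*\omega_Z(D_\theta)=0$ for $i\geq1$.

\noindent
(ii) As $\theta$ varies, the $\omega_{O,\theta}$ form finitely many
isomorphism classes.

\noindent
(iii) There exist a nonsingular variety $Y$ and a proper morphism
$f:Y\to X$ such that $f_*\omega_Y\cong\omega_{O,\theta}$.
\end{lemma}

\begin{proof}
(i) Let $Z'$ be the normalization of $Z$ in the \'etale
$\mu_m$-covering of $O$ defined by $s^m=u$. It has quotient
singularities (\cite{EV} \S3), and these are rational. Choose a
$\mu_m$-equivariant desingularization $Z''\to Z'$, and let
$\rho:Z''\to Z$ be the composite map.

Let $\eta$ be a rational form of top degree on $Z$, and $D$ a prime
divisor of $Z$. Along a prime divisor of $Z'$ lying over $D$ with
ramification index $e$, the form $s\eta$ has order
$$
e\left(\tfrac1m\operatorname{ord}_D(u)+\operatorname{ord}_D(\eta)\right)+e-1.
$$
This integer is nonnegative if and only if
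$\frac1m\operatorname{ord}_D(u)+\operatorname{ord}_D(\eta)>-1$, that is,
$\operatorname{ord}_D(\eta)\geq-\lceil\frac1m\operatorname{ord}_D(u)\rceil$.
So $\omega_Z(D_\theta)$ is the eigensheaf of $\rho_*\omega_{Z''}$ for
the character by which $\mu_m$ acts on $s$, and $\omega_{O,\theta}$ is
the corresponding eigensheaf of $(\pi\rho)_*\omega_{Z''}$. The latter
sheaf does not depend on $Z$, by birational invariance of regular
forms. The Grauert--Riemenschneider theorem for $\rho$ and for
$\pi\rho$ gives the asserted vanishing.

Replacing $(u,m)$ by $(u^k,km)$ does not change $D_\theta$. Replacing
$u$ by $cuv^m$, where $c\in\mC^*$ and $v\in\cO(O)^*$, adds a principal
divisor. Thus only $\theta$ matters.

\noindent
(ii) We may represent all $\theta$ by elements of a bounded subset of
$\Lambda_O\otimes\mQ$. The divisors $D_\theta$ are then supported in
$Z-O$ and have bounded coefficients.

\noindent
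(iii) We may assume that $m\geq3$. Let $F\subset\mP^{m-1}$ be the
Fermat hypersurface of degree $m$. The space $H^0(F,\omega_F)$ is a
line, and scaling the first coordinate by $\zeta\in\mu_m$ multiplies
its generator by $\zeta$. So we may let $\mu_m$ act on $F$ in such a
way that this line and $s$ have inverse characters. Let $Y$ be a
desingularization of $(Z''\times F)/\mu_m$, with its natural map $f$ to
$X$. Since the quotient has rational singularities,
$$
f_*\omega_Y=
\big((\pi\rho)_*\omega_{Z''}\otimes H^0(F,\omega_F)\big)^{\mu_m}
\cong\omega_{O,\theta}.
$$
\end{proof}

Let $\cF$, $\cF'$ be coherent sheaves on a $B$-variety $X$. An
{\it elementary degeneration} of $\cF$ to $\cF'$ is a coherent sheaf on
$X\times\mA^1$, flat over $\mA^1$, whose fiber at $0$ is $\cF'$ and
whose other fibers are translates of $\cF$ by elements of $B$. We say
that $\cF$ {\it degenerates} to $\cF'$ if a finite chain of elementary
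degenerations leads from $\cF$ to $\cF'$. For example, a sheaf with a
finite filtration degenerates to its associated graded, by the Rees
construction.

\begin{lemma}\label{flat}
If $\cF$ degenerates to $\cF'$, then $[\cF]=[\cF']$ in $G_0(X)$. If
moreover $X$ is projective and $\cE$ is a $B$-linearized vector bundle,
then $h^q(\cE\otimes\cF)\leq h^q(\cE\otimes\cF')$ for all $q$.
\end{lemma}

\begin{proof}
For $C=\mA^1$ or $\mG_m$, the pullback $G_0(X)\to G_0(X\times C)$ is
surjective. Hence all fibers of a $C$-flat coherent sheaf have the same
class. Since $B$ is generated by subgroups isomorphic to $\mG_a$ or
$\mG_m$, it acts trivially on $G_0(X)$, and the first assertion
follows. The second one follows from semicontinuity, as
$h^q(\cE\otimes\cF)$ is unchanged when $\cF$ is translated.
\end{proof}

We next state the facts on algebraic mixed Hodge modules that we need,
from \cite{S1,S2,S3}. Embed $X$ as a closed subvariety of a nonsingular
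variety $W$. A mixed Hodge module $M$ on $X$ has an underlying perverse
sheaf, and an underlying right $\mathcal D_W$-module with an increasing
Hodge filtration $F_\bullet M$. Let $\cH(X)$ be the category of those
$M$ for which $F_{-1}M=0$, and set
$$
S(M)=F_0M.
$$
For instance, if $X$ is nonsingular of dimension $d$, then
$\mQ_X^H(d)[d]$ lies in $\cH(X)$, and its image under $S$ is
$\omega_X$.

\smallskip

\noindent
{\bf (H1)} The category $\cH(X)$ is closed under subquotients, and its
objects have finite length. The functor $S$ is exact, with values in
coherent $\cO_X$-modules. Both are independent of $W$, and compatible
with isomorphisms, open restrictions and external products. (See
\cite{S1} 3.2.6, \S5.1 and \cite{S2} \S2, \S4.)

\smallskip

\noindent
{\bf (H2)} Let $f:Y\to X$ be proper, with $Y$ nonsingular of pure
dimension $d$. Then $M=H^if_*\mQ_Y^H(d)[d]$ is a semisimple object of
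$\cH(X)$, and $S(M)=R^if_*\omega_Y$. (See \cite{S1} 5.3.1 and
\cite{S3}.)

\smallskip

\noindent
{\bf (H3)} Every simple Hodge module is the minimal extension
$\IC(U,\mV)$ of a polarizable variation of rational Hodge structure
$\mV$, with quasi-unipotent monodromy at infinity, on an irreducible
nonsingular locally closed subvariety $U$. One may take for $U$ any
dense nonsingular open subset of the support on which the perverse
sheaf is a shifted local system. Assume that $\IC(U,\mV)$ lies in
$\cH(X)$. Let $\pi:Z\to\oU$ be a desingularization which is an
isomorphism over $U$, such that the complement of $j:U\to Z$ is a
divisor with simple normal crossings. Then
$$
S(\IC(U,\mV))=
\pi_*\big(\omega_Z\otimes(\cV^{>-1}\cap j_*F^{-\dim(U)}\cV)\big).
$$
Here $\cV$ is the flat bundle of $\mV$, and $\cV^{>-1}$ is Deligne's
extension whose residues have eigenvalues in $(-1,0]$. (See \cite{S2}
3.21, 3.27 and \cite{S3} \S3.)

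\smallskip

\noindent
{\bf (H4)} Let $j:X\times\mG_m\to X\times\mA^1$ be the inclusion and
$t$ the coordinate of $\mA^1$. Let $\cM^\circ$ be a semisimple Hodge
module on $X\times\mG_m$, with minimal extension
$\cM\subseteq j_*\cM^\circ$. The $V$-filtration of $\cM$ along $t=0$ is
increasing, discretely indexed by $\mQ$, and consists of
$\mathcal D_W[t]$-submodules. It satisfies
$$
F_p\cM=\sum_{k\geq0}\,(V_{<0}\cM\cap j_*F_{p-k}\cM^\circ)\,\partial_t^k,
\qquad
(F_pV_\alpha\cM)\,t=F_pV_{\alpha-1}\cM\quad(\alpha<0).
$$
The module $\bigoplus_{-1\leq\alpha<0}\gr^V_\alpha\cM$, with the
filtration induced by $F_\bullet$, underlies the mixed Hodge module
$\Psi(\cM^\circ)=\psi_t\cM(-1)$ on $X$. Its perverse sheaf is that of
nearby cycles. (See \cite{S1} 3.2.1--3.2.3 and \S5.1.)

\smallskip

On an orbit, the formula in (H3) produces exactly the twisted
canonical sheaves.

\begin{lemma}\label{orbit}
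Let $\mV$ be a polarizable variation of rational Hodge structure on a
$B$-orbit $O\subseteq X$, with quasi-unipotent monodromy at infinity.
Then $\mV$ has finite monodromy, and its Hodge filtration consists of
flat subbundles. If $\IC(O,\mV)$ lies in $\cH(X)$, then
$S(\IC(O,\mV))$ is a finite direct sum of sheaves $\omega_{O,\theta}$.
\end{lemma}

\begin{proof}
Since $O\cong\mG_m^a\times\mA^b$, the group $\pi_1(O)$ is abelian and
is generated by loops around divisors at infinity. The monodromy
representation is semisimple (\cite{De} 1.12). So these loops act by
commuting operators which are diagonalizable and quasi-unipotent, and
the monodromy is finite. On a finite \'etale covering the local system
becomes trivial, and the theorem of the fixed part (\cite{De} 1.11)
shows that the Hodge filtration is constant there.

Thus $F^{-\dim(O)}\cV$ is a flat direct summand of $\cV$, and is a sum
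of flat line bundles with finite monodromy. Every character of finite
order of $\pi_1(O)$ is the monodromy of a root of an invertible
function. So each of these line bundles has a generator $u^{1/m}e$,
where $e$ is a multivalued flat section. For $h$ rational on $Z$, the
residue of the connection in the frame $hu^{1/m}e$ along a boundary
divisor $D$ is
$\operatorname{ord}_D(h)+\frac1m\operatorname{ord}_D(u)$. Therefore the
extension with residues in $(-1,0]$ is $\cO_Z(D_\theta)\,u^{1/m}e$.
We conclude by (H3).
\end{proof}

\section{A degeneration of canonical sheaves}

In this section, $X$ is an arbitrary $B$-variety. Let $\Gamma$ be a
closed subgroup of $B$ isomorphic to $\mG_m$ or to $\mG_a$. Define
$\gamma:\mG_m\to\Gamma$ by $\gamma(t)=t$ in the first case, and by
$\gamma(t)=1/t$ in the second one. In both cases, $t$ is a local
coordinate at a fixed point of $\Gamma$ in its completion $\mP^1$.
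Consider the automorphism
$$
\sigma:X\times\mG_m\to X\times\mG_m,\quad(x,t)\mapsto(\gamma(t)x,t).
$$
For a semisimple object $M$ of $\cH(X)$, we set
$$
\cM^\circ=\sigma_*\big(M\boxtimes\mQ^H_{\mG_m}(1)[1]\big),
$$
and we denote by $M_\Gamma$ the direct sum of the composition factors
of $\Psi(\cM^\circ)$. Iterating the operation $M\mapsto M_\Gamma$ gives
the following result.

\begin{theorem}\label{degeneration}
Let $X$ be any $B$-variety and let $M\in\cH(X)$. Then $S(M)$
degenerates to a finite direct sum of sheaves $S(\IC(U,\mV))$, where
each $\IC(U,\mV)$ is a simple object of $\cH(X)$ and each $U$ is
$B$-stable. These summands admit $B$-linearizations.
\end{theorem}

The proof takes three lemmas. The first one concerns coherent sheaves.

\begin{lemma}\label{limit}
The module $M_\Gamma$ lies in $\cH(X)$, and $S(M)$ degenerates to
$S(M_\Gamma)$.
\end{lemma}

\begin{proof}
By (H1), we have $F_{-1}\cM^\circ=0$ and
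$F_0\cM^\circ=\sigma_*(S(M)\boxtimes\omega_{\mG_m})$. The first formula
of (H4) then gives $F_{-1}\cM=0$ and
\begin{equation}\label{lowest}
F_0\cM=V_{<0}\cM\cap j_*F_0\cM^\circ.
\end{equation}
So $F_0\cM$ is a coherent sheaf on $X\times\mA^1$ without $t$-torsion.
It is flat over $\mA^1$, with fiber $\gamma(t)_*S(M)$ at each $t\neq0$.

By (\ref{lowest}), we have $F_0\cM=F_0V_{<0}\cM$. The second formula of
(H4) shows that the fiber at $0$ is
$$
F_0\cM/(F_0\cM)t=F_0V_{<0}\cM/F_0V_{<-1}\cM.
$$
The $V$-filtration induces a finite filtration of this sheaf, with
associated graded
$$
\bigoplus_{-1\leq\alpha<0}F_0\gr^V_\alpha\cM=F_0\Psi(\cM^\circ).
$$
Moreover, $F_{-1}\Psi(\cM^\circ)=0$ since $F_{-1}\cM=0$. Finally, $S$
is exact, so that a composition series of $\Psi(\cM^\circ)$ filters
$F_0\Psi(\cM^\circ)$ with associated graded $S(M_\Gamma)$.
\end{proof}

To keep track of invariance, we use only the constructible function
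$\chi_M$ on $X$, whose value at $x$ is the Euler characteristic of the
stalk at $x$ of the perverse sheaf of $M$. It is additive in exact
sequences.

\begin{lemma}\label{invariance}
Let $H$ be a subgroup of $B$ normalized by $\Gamma$. If $\chi_M$ is
invariant under $H$, then $\chi_{M_\Gamma}$ is invariant under
$H\Gamma$.
\end{lemma}

\begin{proof}
The function $\chi_{M_\Gamma}=\chi_{\Psi(\cM^\circ)}$ is the
specialization at $t=0$ of the constructible function
$$
\phi(x,t)=\chi_M(\gamma(t)^{-1}x)
$$
in the sense of Verdier \cite{Ve}. Its value at $x$ is the integral of
$\phi$, with respect to the Euler characteristic, over the Milnor fiber
of $t$ at $(x,0)$. Specialization commutes with the maps
$(x,t)\mapsto(bx,\tau(t))$, where $b$ is an automorphism of $X$ and
$\tau$ is an automorphism of $\mP^1$ fixing $0$.

For $h\in H$, we have
$\gamma(t)^{-1}hx=(\gamma(t)^{-1}h\gamma(t))\,\gamma(t)^{-1}x$, whence
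$\phi(hx,t)=\phi(x,t)$. For $b\in\Gamma$, define $\tau$ by
$\gamma(\tau(t))=b\gamma(t)$. Then $\tau$ fixes $0$, and
$\phi(bx,\tau(t))=\phi(x,t)$ for small $t\neq0$. So the specialization
of $\phi$ is invariant under both $h$ and $b$.
\end{proof}

The invariance of $\chi_M$ passes to the composition factors, because
the characteristic cycles of perverse sheaves cannot cancel.

\begin{lemma}\label{factors}
If $\chi_M$ is $B$-invariant, then every composition factor of $M$ has
the form $\IC(U,\mV)$ with $U$ stable under $B$.
\end{lemma}

\begin{proof}
The local Euler obstructions $\Eu_C$ of the irreducible closed
subvarieties $C$ form a basis of the group of constructible functions
on $X$. By Kashiwara's index theorem,
$$
\chi_M=\sum_C\,(-1)^{\dim(C)}\,m_C(M)\,\Eu_C,
$$
where $m_C(M)$ is the multiplicity of the conormal variety of $C$ in
the characteristic cycle of $M$. These multiplicities are nonnegative
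and additive in exact sequences (see \cite{Di} \S4.3, \S5.2).

The function $\Eu_C$ is intrinsic to $C$. Hence $B$ permutes the
finitely many $C$ with $m_C(M)>0$, and being connected, it stabilizes
each of them. If $M'$ is a composition factor, then
$m_C(M')\leq m_C(M)$, so that every $C$ with $m_C(M')>0$ is $B$-stable.
One of these is the support of $M'$. Remove from it its singular locus
and all the other $C$ with $m_C(M')>0$; this leaves a dense $B$-stable
open subset $U$. The characteristic variety of $M'\vert_U$ is the zero
section, so its perverse sheaf is a shifted local system. Now (H3)
applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degeneration}]
By (H1) we may assume that $M$ is semisimple. The group $B$ is the
semidirect product of a unipotent group and a torus $T$. So there is a
chain of closed subgroups
$$
1=H_0\subset H_1\subset\cdots\subset H_n=B
$$
such that $H_k=H_{k-1}\Gamma_k$, where $\Gamma_k$ is isomorphic to
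$\mG_a$ or $\mG_m$ and normalizes $H_{k-1}$. Set $M_0=M$ and
$M_k=(M_{k-1})_{\Gamma_k}$. By Lemma \ref{limit}, the sheaf $S(M)$
degenerates to $S(M_n)$. By Lemma \ref{invariance} and induction,
$\chi_{M_k}$ is invariant under $H_k$. Lemma \ref{factors} applied to
$M_n$ gives the first assertion.

It remains to linearize $S(\IC(U,\mV))$. By Lemma \ref{orbit}, the
restriction of $\mV$ to one orbit in $U$ has finite monodromy. Let
$\tilde B\to B$ be the covering induced by a power map of $T$ which
kills this monodromy. The pullbacks of $\mV$ to $\tilde B\times U$
under the action and under the projection are then isomorphic local
systems, by a unique isomorphism which is the identity over
$1\times U$. Uniqueness implies the cocycle condition. This isomorphism
is algebraic, since both connections have regular singularities. It
preserves the Hodge filtrations, which are flat along orbits by Lemma
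\ref{orbit}. Choosing an equivariant desingularization in (H3), we
obtain a $\tilde B$-linearization of $S(\IC(U,\mV))$. The kernel of
$\tilde B\to B$ is finite and central, and its characters extend to
$\tilde B$. Twisting each eigensheaf of the kernel by a suitable
character yields a $B$-linearization.
\end{proof}

\begin{corollary}\label{finite}
Assume that $B$ has finitely many orbits in $X$. Let $f:Y\to X$ be
proper, where $Y$ has rational singularities. Then each
$R^if_*\omega_Y$ degenerates to a finite direct sum of sheaves
$\omega_{O,\theta}$.
\end{corollary}

\begin{proof}
We may assume that $Y$ is nonsingular. By (H2), applied to each
component of $Y$, we have $R^if_*\omega_Y=S(M)$ for some $M\in\cH(X)$.
Each subvariety $U$ in Theorem \ref{degeneration} contains a dense
orbit $O$, and $\IC(U,\mV)=\IC(O,\mV\vert_O)$. We conclude by Lemma
\ref{orbit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
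The finiteness assertion is Lemma \ref{twisted} (ii). Corollary
\ref{finite} and Lemma \ref{flat} show that (i) implies (ii). For the
converse, take a disjoint union of the varieties constructed in Lemma
\ref{twisted} (iii).
\end{proof}

To pass to structure sheaves, define classes in $G_0(X)$ by
$$
[\cO_{O,\theta}]=\sum_i\,(-1)^i\,[R^i\pi_*\cO_Z(-D_\theta)].
$$

\begin{corollary}\label{signs}
Assume that $B$ has finitely many orbits in $X$. For every irreducible
closed subvariety $Y$ with rational singularities, there are
nonnegative integers $n_{O,\theta}$ such that
$$
[\cO_Y]=\sum_{O,\theta}\,(-1)^{\dim(Y)-\dim(O)}\,n_{O,\theta}\,
[\cO_{O,\theta}].
$$
\end{corollary}

\begin{proof}
Grothendieck duality defines an involution of $G_0(X)$ which commutes
with proper direct images. It sends $[\omega_Y]$ to
$(-1)^{\dim(Y)}[\cO_Y]$, as $Y$ is Cohen--Macaulay. By the vanishing in
Lemma \ref{twisted} (i), it sends $[\omega_{O,\theta}]$ to
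$(-1)^{\dim(O)}[\cO_{O,\theta}]$. Apply it to the expansion of
$[\omega_Y]$ given by Theorem \ref{main}.
\end{proof}

If $X$ is a nonsingular toric variety, then one may take $Z=\oO$. The
line bundles $\cO_Z(-D_\theta)$ are those found by Thomsen \cite{Th} in
the direct images of $\cO_Z$ under the power maps.

\section{Products and vanishing}

In this section, $X$ is projective and $B$ has finitely many orbits in
$X$. We say that $\alpha\in K^0(X)$ is {\it positive} if
$\chi(\alpha\cdot\xi)\geq0$ for all $\xi\in G_+(X)$. By Theorem
\ref{main}, this amounts to the finitely many inequalities
$\chi(\alpha\cdot[\omega_{O,\theta}])\geq0$. Ample line bundles are
positive, by Koll\'ar's vanishing theorem.

On a flag variety, the positive classes are the nonnegative
combinations of the basis dual to the canonical sheaves of Schubert
varieties. In that case, part (i) below states that this dual basis has
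nonnegative structure constants, a known consequence of \cite{Br}.

\begin{theorem}\label{products}
(i) Multiplication by a positive class preserves $G_+(X)$. In
particular, any product of positive classes is positive.

\noindent
(ii) Let $\cE$ be a $B$-linearized vector bundle on $X$, and let
$q\geq0$. Then
$$
H^q(Y,\omega_Y\otimes f^*\cE)=0
$$
holds for every proper, generically finite morphism $f:Y\to X$ from a
variety with rational singularities, if and only if
$H^q(X,\cE\otimes\omega_{O,\theta})=0$ for all $O$ and $\theta$.
\end{theorem}

\begin{proof}
(i) We decompose the diagonal, as in \cite{Br} \S2. The orbits of
$B\times B$ in $X\times X$ are the products $O\times O'$, and
$\Lambda_{O\times O'}=\Lambda_O\oplus\Lambda_{O'}$. Using a product of
desingularizations, we see that the twisted canonical sheaves of
$X\times X$ are the $\omega_{O,\theta}\boxtimes\omega_{O',\theta'}$.

Let $\xi=[R^if_*\omega_Y]$. Then
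$\diag_*\xi=[R^i(f,f)_*\omega_Y]$, so that Theorem \ref{main} yields
$$
\diag_*\xi=\sum\,n_{O,\theta,O',\theta'}\,
[\omega_{O,\theta}\boxtimes\omega_{O',\theta'}]
$$
with nonnegative integer coefficients. Let $p_1$, $p_2$ be the two
projections. Multiplying by $p_2^*\alpha$ and applying $p_{1*}$, we get
$$
\alpha\cdot\xi=\sum\,n_{O,\theta,O',\theta'}\,
\chi(\alpha\cdot[\omega_{O',\theta'}])\,[\omega_{O,\theta}].
$$
This lies in $G_+(X)$ if $\alpha$ is positive. If $\beta$ is also
positive, then $\chi(\beta\alpha\cdot\xi)\geq0$.

\noindent
(ii) By the Grauert--Riemenschneider theorem,
$H^q(Y,\omega_Y\otimes f^*\cE)=H^q(X,\cE\otimes f_*\omega_Y)$. The
condition is therefore sufficient by Corollary \ref{finite} and Lemma
\ref{flat}, and necessary by Lemma \ref{twisted} (i).
\end{proof}

Suppose now that $X$ is toric, and let $\Lambda$ be the character group
of its torus. Then $\Lambda_O$ is a saturated sublattice of $\Lambda$.
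An ample linearized line bundle $\cL_P$ corresponds to a lattice
polytope $P$, with one face $P_O$ for each orbit $O$.

\begin{corollary}\label{toric}
Let $f:Y\to X$ be a proper morphism to a projective toric variety,
where $Y$ has rational singularities, and let $i\geq0$. There are
nonnegative integers $n_{O,\theta}$ such that, for every ample $\cL_P$,
$$
h^0(X,\cL_P\otimes R^if_*\omega_Y)=
\sum_{O,\theta}\,n_{O,\theta}\,
\#\big(\relint(P_O)\cap(\theta+\Lambda)\big).
$$
\end{corollary}

\begin{proof}
By Theorem \ref{main} and Koll\'ar's vanishing theorem, it suffices to
compute $h^0(\cL_P\otimes\omega_{O,\theta})$. Translate $P$ so that
$0\in P_O$, and choose $Z$ toric. Let $v$ be the primitive generator of
a ray in the fan of $Z$. A rational section of
$\omega_Z\otimes\pi^*\cL_P$ of weight $\mu\in\Lambda_O$ has order
$\langle\mu,v\rangle-\min_{P_O}v-1$ along the corresponding divisor. So
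it is a section of $\omega_Z(D_\theta)\otimes\pi^*\cL_P$ if and only if
$\langle\mu+\theta,v\rangle>\min_{P_O}v$ for all $v$. These
inequalities say that $\mu+\theta$ lies in $\relint(P_O)$.
\end{proof}

\noindent
{\sl Example.} We show that the twists are needed, even for
subvarieties and even if real coefficients are allowed. Let $X$ be the
toric threefold of the simplex $P$ with vertices $e_1$, $e_2$, $e_3$,
$-e_1-e_2-e_3$, and let $\cL=\cL_P$. Thus $X$ is the quartic
$x_0^4=x_1x_2x_3x_4$ in $\mP^4$. All proper faces of $P$ are unimodular
simplices. So for an orbit $O$ of dimension $j$, we have
$\chi(\omega_{\oO}\otimes\cL^k)=E_j(k)$, where
$$
E_0=1,\quad E_1=k-1,\quad E_2=\binom{k-1}{2},\quad
E_3=\tfrac23k^3-k^2+\tfrac73k-1.
$$
Note that $E_j(1)\geq0$ for all $j$. Define a linear form $\ell$ on
polynomials of degree at most $3$ by $\ell(1)=\ell(k)=\ell(k^2)=1$ and
$\ell(k^3)=-\frac12$. Then $\ell(E_0)=1$ and $\ell(E_j)=0$ for
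$j\geq1$. Therefore the linear form
$$
\xi\mapsto\ell\big(k\mapsto\chi(\xi\cdot[\cL\boxtimes\cL^k])\big)
$$
on $G_0(X\times X)$ is nonnegative on the canonical sheaves of all
orbit closures.

Now let $Y\subset X\times X$ be the graph of the endomorphism of $X$
that extends the fifth power map of the torus. Then $Y\cong X$ has
rational singularities, and
$$
\chi(\omega_Y\otimes(\cL\boxtimes\cL^k))=E_3(1+5k)
=\tfrac{250}{3}k^3+25k^2+\tfrac{35}{3}k+1.
$$
The value of $\ell$ on this polynomial is $-4$. So $[\omega_Y]$ is not
a nonnegative combination of canonical sheaves of orbit closures.

\section{Counting multiplicities by rational points of polytopes}

The Grothendieck group of affine space carries no information beyond
the rank. But the degeneration of Section 2 respects gradings, and the
twists $\theta$ then appear in the degrees of generators.

Let $R$ be a $\mZ^r$-graded domain which is a finite module over the
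subalgebra generated by homogeneous elements $x_1,\ldots,x_n$. Assume
that their degrees $a_1,\ldots,a_n$ lie in an open half-space bounded
by a linear hyperplane, and that $\Spec(R)$ has rational singularities.
The module $\omega_R$ of top degree forms has a natural grading, in
which $dh$ has the same degree as $h$.

\begin{theorem}\label{series}
There is a finite family $\Theta$ of rational points of the cube
$[0,1]^n$, with repetitions allowed, such that
$\sum_i\theta_ia_i\in\mZ^r$ for all $\theta\in\Theta$ and
$$
\sum_{\lambda\in\mZ^r}\,\dim(\omega_R)_\lambda\,z^\lambda=
\sum_{\theta\in\Theta}\,
\frac{z^{\theta_1a_1+\cdots+\theta_na_n}}
{\prod_{i,\,\theta_i>0}\,(1-z^{a_i})}.
$$
\end{theorem}

A Gr\"obner degeneration would give a formula of this kind with
uncontrolled numerators. The content of the theorem is that each
exponent is a combination, with coefficients in $(0,1]$, of the degrees
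in its own denominator. So all terms count points in open cones with
the same apex.

\begin{proof}
Let $X=W=\mA^n$ and $B=\mG_m^n$. The grading defines an action of
$\mG_m^r$ on $X$, generated by the vector fields
$\delta_k=\sum_ia_{ik}x_i\partial_i$ for $1\leq k\leq r$. We identify
sheaves on affine varieties with their global sections. Call
$M\in\cH(X)$ {\it graded} if its $\mathcal D$-module is the direct sum
of the spaces
$$
M_\lambda=\{s~\vert~s\,\delta_k=-\lambda_ks\text{ for all }k\},
\qquad\lambda\in\mZ^r,
$$
and $F_0M$ is a graded subspace. (The sign appears because a vector
field acts on top degree forms, on the right, by minus the Lie
derivative.) Subquotients of graded objects are graded, since their
Hodge filtrations are the induced ones.

Let $Y$ be a $\mG_m^r$-equivariant desingularization of $\Spec(R)$, and
let $f:Y\to X$ be the proper morphism given by the $x_i$. Let $M$ be
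the module of (H2) for $i=0$. Its $\mathcal D$-module is an equivariant
one, being a direct image of $\omega_Y$ under an equivariant morphism.
Hence $M$ is graded, and $S(M)=\omega_R$ as graded modules.

We claim that for any subtorus $\Gamma\cong\mG_m$ of $B$ and any graded
semisimple $M$, the module $M_\Gamma$ is graded, and $S(M_\Gamma)$ has
the same Hilbert series as $S(M)$. Give $t$ degree $0$. The
automorphism $\sigma$ preserves the $\delta_k$, so $\cM^\circ$ and
$F_0\cM^\circ$ are graded. The submodule $\cM$ of $j_*\cM^\circ$ and
the subspaces $V_\alpha\cM$ are stable under the $\delta_k$, hence
graded. By (\ref{lowest}), $F_0\cM$ is graded as well, and then so are
$\Psi(\cM^\circ)$ and $M_\Gamma$. The module $F_0\cM$ is finitely
generated over $\mC[x_1,\ldots,x_n,t]$, and the $a_i$ lie in an open
half-space. So each homogeneous component of $F_0\cM$ is a finitely
generated flat $\mC[t]$-module, and its fibers at $1$ and at $0$ have
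the same dimension. The filtrations used in Lemma \ref{limit} are
graded, which proves the claim.

By the proof of Theorem \ref{degeneration}, it now suffices to treat a
graded module $\IC(O,\mV)$, where $O$ is the open orbit in a coordinate
subspace $\mA^I$. Here we may take $Z=\mA^I$. By the proof of Lemma
\ref{orbit}, $S(\IC(O,\mV))$ is a free module over
$\mC[x_i,\,i\in I]$, with a basis of elements
$$
\prod_{i\in I}x_i^{\theta_i}\cdot\bigwedge_{i\in I}\frac{dx_i}{x_i}
\otimes e,
$$
where $\theta_i\in(0,1]\cap\mQ$ and $e$ is a multivalued flat section.
Such an element is killed on the right by $x_j$, hence by
$x_j\partial_j$, for $j\notin I$. The remaining terms of $\delta_k$ act
by minus the Lie derivative. So this element is homogeneous of degree
$\sum_{i\in I}\theta_ia_i$, and that degree lies in $\mZ^r$. Setting
$\theta_j=0$ for $j\notin I$ gives the formula.
\end{proof}

Finally, let $G$ be a connected reductive group with maximal unipotent
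subgroup $N$. Let $Y$ be an irreducible affine $G$-variety which is
factorial and has rational singularities. Assume that all $G$-invariant
regular functions and all invertible regular functions on $Y$ are
constant. Let $m(\lambda)$ be the multiplicity in $\mC[Y]$ of the
simple module with highest weight $\lambda$. Choose nonconstant
homogeneous generators of the algebra $\mC[Y]^N$, with weights
$a_1,\ldots,a_n$, and set
$$
P(\mu)=\{y\in\mR_{\geq0}^n~\vert~y_1a_1+\cdots+y_na_n=\mu\}.
$$

\begin{corollary}\label{mult}
The $P(\mu)$ are polytopes. There exist a weight $\kappa$, an integer
$d\geq1$ and a function $w:\frac1d\mZ_{\geq0}^n\to\mZ_{\geq0}$ such
that
$$
m(\lambda)=\sum_{y\in P(\lambda+\kappa)\cap\frac1d\mZ^n}w(y)
$$
for every dominant weight $\lambda$. The integer $w(y)$ depends only on
the support of $y$ and on its class modulo $\mZ^n$.
\end{corollary}

\begin{proof}
The algebra $R=\mC[Y]^N$ is finitely generated and has rational
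singularities, see \cite{Po}. It is graded by the weight lattice, and
$\dim R_\lambda=m(\lambda)$. A nontrivial monomial of weight $0$ in the
generators would be $G$-invariant, hence a nonzero constant, and this
would make some generator invertible. So the $a_i$ lie in an open
half-space, and the $P(\mu)$ are bounded.

The group $N$ is connected and has no nontrivial characters, and the
units of $\mC[Y]$ are constant. Hence the irreducible factors of an
$N$-invariant function are $N$-invariant, and $R$ is factorial. The
graded reflexive module $\omega_R$ of rank one is therefore free on a
homogeneous generator; let $\kappa$ be its degree. Then
$m(\lambda)=\dim(\omega_R)_{\lambda+\kappa}$.

Apply Theorem \ref{series}, and let $d$ be a common denominator of the
points of $\Theta$. Let $w(y)$ be the number of $\theta\in\Theta$ that
have the same support as $y$ and are congruent to $y$ modulo $\mZ^n$.
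Since $0<\theta_i\leq1$ on the support of $\theta$, these two conditions
hold exactly when $y-\theta$ is a nonnegative integer vector vanishing
outside that support. Expanding the geometric series gives the formula.
\end{proof}

Corollary \ref{mult} applies to the Kronecker coefficients of
partitions with at most $a$, $b$, $c$ parts, by taking for $Y$ the dual
of $\mC^a\otimes\mC^b\otimes\mC^c$. It applies to the plethysms of a
fixed Schur functor $S_\nu$, by taking the dual of
$S_\nu(\mC^a)\otimes\mC^b$. It also applies to branching from a simply
connected semisimple group $\hat G$ to a connected reductive subgroup
$G$. For this, let $\hat T\hat N$ be a Borel subgroup of $\hat G$, and
let $G\times\hat T$ act on $Y=\Spec\mC[\hat G]^{\hat N}$.

For tensor product multiplicities, Berenstein and Zelevinsky \cite{BZ}
gave explicit formulae that count lattice points without weights. On
the other hand, Kahle and Micha{\l}ek \cite{KM} showed that plethysm
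multiplicities along a ray need not count the lattice points in the
dilates of any rational polytope. Corollary \ref{mult} shows that a
positive polyhedral formula exists in all these cases, once a shift and
periodic weights are allowed. Our proof does not compute these weights.

\end{document}
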